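# Hyperscaling for a stochastic sandpile and for interface depinning in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling relations that connect avalanches to interface roughness, for a stochastic sandpile that maps exactly onto the lattice quenched Edwards–Wilkinson model. In $d=2$ and $d=3$, the $q$th moment of the avalanche size has exponent $2+(q-1)(d+\chi)$ for every $q\ge1$, where $\chi$ is the roughness exponent. Hence $D=d+\chi$, and these moments show no multiscaling. We also obtain $\nu=1/(2-\chi)$ and $\gamma=2\nu$, and therefore $2+d=D+1/\nu$. Exponents are defined as upper limits, and no scaling hypothesis is used.

## I. Introduction

A slowly driven sandpile relaxes through avalanches whose size is limited only by the system [1]. An elastic interface pushed through a random medium does the same near its depinning threshold [2,3]. The two problems are linked by reading the accumulated topplings as an interface height [4,5]. From this link Lauritsen and Alava [5] obtained $2+d=D+1/\nu$, where $D$ is the avalanche dimension and $\nu$ the correlation length exponent. Their argument assumes that one roughness exponent $\chi$ governs both the width and the advance of the interface, and that $D=d+\chi$.

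These assumptions also underlie the Narayan–Fisher conjecture $\tau=2-2/(d+\chi)$ for the avalanche exponent [3]. It has been checked to first order in $4-d$ [6] and numerically [7]. Such scaling is not automatic: simulations of the Bak–Tang–Wiesenfeld (BTW) model show a breakdown of simple scaling [8].

Rigorous work has addressed neighbouring questions. Mean-field avalanche exponents are known for the BTW model in $d\ge5$ [9]. For activated random walk in $d=1$, the driven and fixed-energy critical densities agree [10]. For the same model, Johnson, Junge and Meisel proved that avalanches are heavy-tailed, and conjectured that fluctuations and avalanches share one exponent [11]. Scaling relations have been proved for equilibrium interfaces [12]. We know of no proof of hyperscaling at depinning, or for an undirected stochastic sandpile, in $d=2$ or $3$.

Here we give one. The difficulty is that a rough interface might advance through many thin avalanches and never through a thick one. We exclude this by showing that, with probability bounded below, the medium contains a macroscopic weak layer in which the interface cannot stop.

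## II. Sandpiles

Throughout, $d\in\{2,3\}$. The sizes $L,\ell$ and their ratios are powers of two. A box of radius $L$ is a translate of $\Lambda_L=\{x\in\mathbb Z^d:|x|_\infty<L\}$, and its inner half is the corresponding translate of $\Lambda_{L/2}$.

Each site of $\Lambda_L$ carries a real mass $z_x$ and a threshold $z_c$. If $z_x>z_c$, the site topples:
$$z_x\to z_x-2d\alpha,\qquad z_y\to z_y+\alpha\quad\text{for each neighbour }y .$$
Here $\alpha$ is a fresh exponential variable of mean one. The threshold is then redrawn from a density $P$, which is supported in $[-1,1]$ and has $\sqrt P$ Lipschitz on $\mathbb R$. Mass leaving the box is lost. When all sites are stable, a unit grain is added at a uniformly chosen site. This is a random-threshold pile as in [5], with the transferred amount also random.

Let $H(x)$ be the sum of the amounts $\alpha$ used at $x$. Let $F(x)$ be the initial mass plus the added grains. The avalanche size $s$ is the increase of $M=\sum_xH(x)$ caused by one grain. The width is given by $w(L)^2=|\Lambda_L|^{-1}\sum_x\operatorname{Var}H(x)$, at given $F$. In the steady state we set
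$$\chi=\limsup_{L\to\infty}\frac{\log w(L)}{\log L},\qquad \sigma(q)=\limsup_{L\to\infty}\frac{\log\langle s^q\rangle}{\log L}.$$
The usual ansatz $s^{-\tau}f(s/L^D)$ for the size distribution makes $\sigma$ linear with slope $D$.

Let $G_B=(-\nabla^2)^{-1}$ with zero values outside $B$, and let $e_L=G_{\Lambda_L}1$. We measure the bulk density by $\zeta_L=\sum_x e_L(x)z_x/\sum_x e_L(x)$. Given the critical density $\zeta_c$, the finite-size correlation length $\xi(\Delta)$ is the largest $L$ with $\langle(\zeta_L-\zeta_c)^2\rangle\ge\Delta^2$.

The fixed-density pile lives on $\mathbb Z^d$. It starts from $z\equiv\zeta$, with one forced toppling at every site. Let $m(\Delta)$ be the mean final value of $H(0)$ at $\zeta=\zeta_c-\Delta$. This is the integrated susceptibility, so we set
$$\nu=\limsup_{\Delta\downarrow0}\frac{\log\xi(\Delta)}{\log(1/\Delta)},\qquad \gamma=1+\limsup_{\Delta\downarrow0}\frac{\log m(\Delta)}{\log(1/\Delta)}.$$

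**Theorem.** *There is a $\zeta_c$ such that the fixed-density pile stabilizes for $\zeta<\zeta_c$ and does not for $\zeta>\zeta_c$. One has $(4-d)/3\le\chi<2$ and*
$$\sigma(q)=2+(q-1)(d+\chi)\quad(q\ge1),\qquad \nu=\frac1{2-\chi},\qquad\gamma=2\nu. \tag{1}$$
*Moreover, for any $a<\chi$ and $q_0\ge3$ there is an infinite sequence of sizes along which $w(L)\ge cL^a$ and*
$$\langle s^q\rangle\asymp L^2\,[L^dw(L)]^{q-1},\qquad 1\le q\le q_0. \tag{2}$$

Here $\asymp$ means equality up to constant factors. Constants $c,C>0$ never depend on the system size. The results are Eqs. (1) and (2); the bounds on $\chi$ are tools, proved to keep the argument self-contained.

## III. Interface depinning

Place *wells* $(h,z_c)$ above each site, according to independent Poisson processes of intensity $dh\,P(z_c)dz_c$. Call $H$ *stable* on $B$, for force $F$ and boundary values $g$, if each $H(x)$ is the height of a well and
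$$\nabla^2H(x)-z_c(x,H(x))+F(x)\le0,\qquad x\in B .$$
These are the pinned states of the lattice quenched Edwards–Wilkinson model with point disorder.

For finite $B$ stable functions exist: round a large multiple of $G_B1$ up to the next wells. They are bounded below by the maximum principle, and the minimum of two is stable. So there is a least one, $h_B[F,g]$. We abbreviate $h_{\Lambda_L}$ to $h_L$.

In the pile, $z=F+\nabla^2H$, and a toppling moves $H(x)$ to the next well. It cannot carry $H$ past a stable function lying above it, which is the no-passing rule [13]. Once $G_{\Lambda_L}(F-1)>0$, all stable functions are positive, so $H=h_L[F,0]$.

We use four properties.

*Comparison.* A stable function stays stable when $F$ or $g$ is lowered, or when wells are added. Thus $h_B$ increases with $F$ and $g$, and decreases when wells are added. Its restriction to $B'\subset B$ is the least stable function for its own boundary values, since a smaller one could be patched in.

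*Tilt symmetry* [3]. For deterministic $B,F,\phi$,
$$h_B[F,\phi]=\phi+G_B(F+\nabla^2\phi)+E,\qquad E\overset{\rm law}=h_B[0,0]. \tag{3}$$
To see this, shift the wells at each site by the deterministic part of (3). We call $(B,F,\phi)$ a *test* and $E$ its *error*. Tests on disjoint boxes are independent. The same shift shows that the laws of the masses, the thresholds and the next avalanche do not depend on $F$. This is the steady state. It also gives $\langle s\rangle\asymp L^2$.

*Gluing.* Let $H_i$ be stable on $B_i$ at a common force, with boundary values $g_i$, each site lying in finitely many $B_i$. Suppose that $\phi\le g_i$ on $U\cap\partial B_i$, and that each $x\in U$ lies in some $B_i$ with $H_i(x)\le\phi(x)$. Then
$$\psi(x)=\min\{H_i(x):x\in B_i\}\le\phi(x)$$
is stable on $U$, for any boundary values lying below all the $H_i$ and $g_i$. Indeed, where $H_i$ attains the minimum, $\psi\le H_i$ at every neighbour.

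*Harris inequality* [14]. Events preserved by the removal of wells are positively correlated.

We also need standard lattice estimates [15]:

- $e_L(x)\le(L^2-x_i^2)/2$ for each coordinate $i$, and $e_L\ge\kappa L^2$ on $\Lambda_{L/2}$, with $0<\kappa\le1/2$.
- The Green function of a box of radius at most $2K\ell$, summed over a set of diameter $C\ell$, is $O(\ell^2\log K)$ for $K\ge2$.
- A harmonic function in a box of radius $\ell$ has gradient at most $C/\ell$ times its oscillation on the inner half.

**The critical density.** Site percolation on $\mathbb Z^{d+1}$ with density close to one contains the graph of a positive 1-Lipschitz function on $\mathbb Z^d$, whose heights have uniform exponential tails [16]. Apply this to long intervals of heights, called open when they contain a well. We get a stable $H^*\ge0$ at some constant force $-C$, with exponential tails. Hence
$$-(C+1)e_L\le h_L[-C,0]\le H^* .$$
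By (3), the medians of $-h_L[0,0](0)/e_L(0)$ are bounded. Let $\zeta_c$ be any limit point of them.

**From now on forces are measured from $\zeta_c$.** Put
$$v_L=h_L[0,0],\qquad V_L=\max|v_L|,\qquad Y_L^\pm=\max_{\Lambda_{L/2}}\frac{\pm v_L}{e_L}.$$
The quantities $V$ and $Y^\pm$ of an error are defined in the same way. By the choice of $\zeta_c$,
$$\lim_{L\to\infty}\mathbb P(Y^\pm_L>t)=0\quad\Longrightarrow\quad t\ge0. \tag{4}$$

Fix $p\ge2000$, large in terms of $d$, and define
$$W(L)=\sup_{y>0}\,y\,\mathbb P(V_L>y)^{1/p},\qquad \chi_p=\limsup_{L\to\infty}\frac{\log W(L)}{\log L}.$$
The bounds above give $W(L)\le CL^2$. We shall find that $\chi_p=\chi$.

**A lower bound.** We use the Harris-type argument of [3,17]. Write $W=W(L)$, and consider the event that some stable function on $\Lambda_L$, with zero boundary values, has $|H|\le2W$. At force $0$ its probability is at least $1-2^{-p}$. At force $f=5W/(\kappa L^2)$ it is at most $2^{-p}$, by (3).

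Raising the force by $f$ amounts to lowering all thresholds by $f$. For the wells with $|h|\le2W$, the two Poisson laws have squared Hellinger distance at most $Cf^2L^dW$. This must be bounded below, so
$$W(L)\ge cL^{(4-d)/3}. \tag{5}$$
In particular $\chi_p\ge1/3$. This is where $d<4$ matters.

**Peaks.** For $a<\chi_p<b$ there are arbitrarily large $L$ with
$$W(\ell)\le W(L)\max\{(\ell/L)^a,(\ell/L)^b\}\quad\text{for all }\ell. \tag{6}$$
To find one, take a record $L_0$ of $W(\ell)/\ell^a$, and maximize $W(\ell)/\ell^b$ over $\ell\ge L_0$. Such scales are known as Pólya peaks. They satisfy $W(L)\ge cL^a$.

We call $L$ *$\omega$-regular* if $W(\ell)\le\omega(\ell/L)^{1/4}$ for all $\ell\le L$. A peak with $a\ge1/4$ is $W(L)$-regular.

## IV. Interface fluctuations

The aim of this section is Eq. (11): near a peak, with probability bounded below, the interface rises by an amount of order $W$ over a macroscopic region. The comparison with test functions is borrowed from stochastic homogenization [18].

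### A. Continuity

*Let $L$ be $\omega$-regular. With probability at least $1-\epsilon$, all functions $H=h_L[F,0]$ with $|F|\le\omega/L^2$ and $|H|\le\omega$ simultaneously satisfy*
$$|H(x)-H(y)|\le C_\epsilon\,\omega\,(|x-y|/L)^{1/8},\qquad x\in\Lambda_{L/2},\ y\in\Lambda_L. \tag{7}$$

As in [11], random boundary values are handled by a union bound. Let $k$ be a large power of two depending only on $d$. Put $\ell_j=Lk^{-j}$ and $\omega_j=\omega k^{-j/8}$. For $j\ge1$ with $\ell_j\ge k$, consider all tests of the following form:

- the box has radius $\ell_j$ and centre in $(\ell_j/4)\mathbb Z^d\cap\Lambda_L$;
- the force is $\pm\omega/L^2$;
- the boundary values lie in $\omega_j\mathbb Z\cap[-2\omega,2\omega]$ and are constant on the cubes of a grid of mesh $\max(1,\ell_{j+2})$.

There are at most $k^{C_kj}$ of them. Each error exceeds $\omega_j$ in modulus with probability at most $k^{-jp/8}$. Since $p$ is large, with probability at least $1-\epsilon$ none does so for any $j\ge j_0(\epsilon)$.

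Extend $H$ by zero, and set
$$o_j(x)=\max_{|y-x|_\infty\le\ell_j}|H(y)-H(x)|,\qquad r(x)=1-|x|_\infty/L .$$
Let $J$ be the maximum of $r(x)o_j(x)/\omega_j$ over $x\in\Lambda_L$ and $j\ge1$. Suppose $J>0$ is attained at $(x,j+1)$, so that $\ell_{j+1}\ge1$. If $j<j_0$ or $r(x)\le4k^{-j}$, then $J\le C_\epsilon$, because $o_{j+1}\le2\omega$.

Otherwise take a test box $B$ of radius $\ell_j$ centred within $\ell_j/4$ of $x$. On $B\cup\partial B$ we have $r\ge r(x)/2$. Write $J'=J/r(x)$. On $\partial B$, the function $H$ has oscillation at most $4J'\omega_j$, and it lies between two test data that differ by at most $2J'\omega_{j+2}+2\omega_j$.

By comparison and (3), $H$ is within $2J'\omega_{j+2}+4\omega_j$ of a harmonic function on $B$, whose oscillation is at most $C(J'+1)\omega_j$. The gradient estimate gives
$$o_{j+1}(x)\le CJ'(\omega_{j+2}+\omega_j/k)+C\omega_j ,$$
with $C$ independent of $k$. Thus $J\le Ck^{-1/8}J+Ck^{1/8}$. For large $k$ this bounds $J$, and (7) follows.

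### B. One change of scale

*Let $L=K\ell$ with $K,\ell\ge2$. Let $t\in\mathbb R$, $\mu>0$, $T\ge|t|+\mu$ and $N=K^{d+2}T/\mu$. For either sign,*
$$\pm v_L\le(t+\mu)e_L+C(|t|+\mu)L\ell+CT\ell^2\log K \tag{8}$$
*outside an event of probability at most*
$$\mathbb P(V_L>TL^2)+CN^2\left[\mathbb P(Y_\ell^\pm>t)^2+\mathbb P(V_\ell>T\ell^2)\right]. \tag{9}$$

Comparison works in both directions, so it suffices to treat the upper sign. A *cell* is a box of radius $\ell$ centred in $(\ell/2)\mathbb Z^d\cap\Lambda_L$. The inner halves of the cells cover $\Lambda_L$. Let $U=\{|x|_\infty<L+\ell\}$, and for each cell $B_1$ define
$$\phi_0=(t+\mu)G_U1,\qquad \phi_{B_1}=\phi_0+(1+1/\kappa)\,T\,G_U1_{B_1^*}.$$
Here $B_1^*$ is the union of the cells meeting $B_1$.

We use the tests $(B,0,\phi+u)$, where $B$ is a cell and $\phi$ is one of these functions. The level $u$ runs in steps of $\kappa\mu\ell^2$ from
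$$u_0=C(|t|+\mu)L\ell+CT\ell^2$$
to just above $u_0+3TL^2$. For each $\phi$ there are at most $CN$ tests. The first and last terms of (9) allow us to assume that $V_L\le TL^2$ and that all errors are at most $T\ell^2$ in modulus.

Call a cell *bad for $\phi$* if its error has $Y^+>t$ at some level. If no cell is bad for $\phi_0$, take $\phi=\phi_0$. Otherwise choose a bad cell $B_1$ and take $\phi=\phi_{B_1}$. We may assume that no cell disjoint from $B_1$ is bad for $\phi_{B_1}$. By independence and a union bound over pairs, this costs the middle term of (9).

Every cell and level now satisfies
$$h_B[0,\phi+u]\le\phi+u-\kappa\mu\ell^2\quad\text{on the inner half of }B.$$
For cells that are not bad this follows directly from (3). For cells meeting $B_1$, the extra curvature absorbs the error.

Outside $\Lambda_L$ we have $G_U1\le2L\ell$. So the choice of $u_0$ makes both $\phi+u$ and $h_B[0,\phi+u]$ nonnegative there. If $v_L\le\phi+u$, comparison on $B\cap\Lambda_L$ therefore gives $v_L\le h_B[0,\phi+u]$. Hence the bound $v_L\le\phi+u$ also holds one level lower. It holds at the top level, so it holds at $u_0$. The Green function estimate now gives (8).

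### C. Typical fluctuations

*There are $K_1,\eta_1>0$ such that, if $L$ is large and $W(L)$-regular, then for at least one sign*
$$\mathbb P\big(Y^\pm_{L/K_1}>\eta_1W(L)/L^2\big)\ge\eta_1. \tag{10}$$

Apply B with $t=\mu=y/L^2$ and $T=y/(\ell^2\log K)$. Writing $W=W(L)$, we get
$$\mathbb P(V_L>C_1y)\le CK^{14}\Big[\sum_\pm\mathbb P(Y_\ell^\pm>y/L^2)^2+\big(WK^{-1/4}\log K/y\big)^p\Big],$$
with $C,C_1$ independent of $K$.

By the definition of $W$, we can choose $y$ so that the left side is at least $\frac12(W/C_1y)^p$. Then $y\ge cW$. Fix $K=K_1$ so large that the last term contributes at most $\frac14(W/C_1y)^p$. The sum of squares is then at least $c(W/y)^p$. It is also at most $C(W/y)^{2p}$, because $|Y_\ell^\pm|\le V_\ell/(\kappa\ell^2)$. Hence $y\asymp W$, and (10) follows.

### D. Many changes of scale

*Suppose $W(\ell)\le A\ell^2(\ell/\ell_0)^{1/100}$ for all $\ell\ge\ell_0\ge2$. Let $R_0$ exceed a constant depending on $d$. If $|t|\le AR_0^{1/20}$ and $\mathbb P(Y^\pm_{\ell_0}>t)\le R_0^{-50}$, then*
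$$\mathbb P\big(Y^\pm_{R\ell_0}>t+AR_0^{-1/20}\big)\le R^{-30}\quad\text{for all }R\ge R_0 .$$

Apply B with $L=R\ell_0$, $R^{1/10}\le K\le R$, $\mu=AK^{-1/2}$ and $T=AK^{1/2}$. Whenever $|t'|+\mu\le T$, it gives
$$\mathbb P(Y_L^\pm>t'+CAK^{-1/2})\le CR^{12}\big[\mathbb P(Y^\pm_{L/K}>t')^2+R^{-p/25}\big].$$

For $R\le R_0^2$ take $K=R$. The right side is then at most $CR^{-38}$. For larger $R$ take $R^{1/10}\le K<2R^{1/10}$ and use induction. The right side is then at most $CR^{-42}$.

The shifts of $t$ add up to at most $CAR_0^{-1/10}\le AR_0^{-1/20}$. This also ensures $|t'|+\mu\le T$ at every step.

### E. Dips increase the pinning force

*Given $\eta>0$, there is $\rho>0$ such that the following holds for all large $K$, and then all large $\ell$. Let $\ell$ be $\omega$-regular, and put $A=\omega/\ell^2$ and $f=A(\log K)^{-6}$. Suppose $|t|\le A$ and*
$$\mathbb P(Y^-_\ell>-t+\eta A)\ge\eta,\qquad \mathbb P(Y^+_{\rho\ell}>t+A/K)\le K^{-100}.$$
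*Then $\mathbb P(Y^+_{K\ell}>t-f)\le K^{-60}$.*

We hang a stable function from the dips, in the manner of Dirr, Dondl and Scheutzow [19]. Let $L=K\ell$, $F=-t+2f$ and $\beta=\eta\kappa\omega/4$.

With probability at least $\eta$, $h_\ell[F,0]\le-2\beta$ somewhere in the inner half. Apply (7) with $\omega$ enlarged by a factor depending on $\eta$, choose $\rho$ small, and put $r=8\rho\ell$. Then, with probability at least $\eta/2$, $h_\ell[F,0]\le-\beta$ on a Euclidean ball of radius $2r$ centred at a point of $\rho\ell\mathbb Z^d$. Call that point a *pin*.

Perform this test in the disjoint boxes of radius $\ell$ centred in $2\ell\mathbb Z^d\cap\Lambda_{2L}$. Except with probability $CK^de^{-c(\log K)^d}$, every site of $\Lambda_L$ is within $r_1=\ell\log K$ of a pin. Define
$$\Psi(u)=\beta\big[(r/r_1)^d-(r/u)^d\big],\qquad \phi(x)=\Psi\big(\max\{r,\operatorname{dist}(x,\text{pins})\}\big).$$
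Then $-\beta\le\phi\le0$ on $\Lambda_L$. For $r\le|x-y|\le2r_1$,
$$\nabla_x^2\Psi(|x-y|)\le-cA(\log K)^{-d-2}\le-3f .$$

Next consider the tests $(B,F,\Psi(|\cdot-y|))$. Here $y$ is any possible pin position, and $B$ has radius $\rho\ell$, is centred in $(\rho\ell/2)\mathbb Z^d$, and lies with its boundary in this annulus about $y$. There are at most $CK^{2d}$ such tests. Except with probability $CK^{2d-100}$, all their errors have $Y^+\le t+f$. By (3), each solution then lies below $\Psi(|\cdot-y|)$ on the inner half of its box.

Except with probability $CK^{2d-p}$, all solutions of both kinds exceed $-K\omega$.

Now glue the solutions that contain a pin with the small solutions belonging to actual pins. Sites within $2r$ of a pin are covered by the first kind, and the remaining sites by the second. All boundary data dominate $\phi$. Therefore $h_L[F,-K\omega]\le0$. By (3), the error of this test has
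$$Y^+\le t-2f+A/(\kappa K)\le t-f,$$
as claimed.

### F. The bound $\chi_p<2$

Suppose $\chi_p=2$. Take peaks $L_n\to\infty$ with $a=2-1/n$ and $b=2+1/n$, and let $A_n=W(L_n)/L_n^2$. Along a subsequence, $Y^\pm_{\theta L_n}/A_n$ converges in law to a variable $Z^\pm_\theta$, for every $\theta\in2^{\mathbb Z}$. By (6), $\mathbb P(|Z_\theta^\pm|>y)\le(\kappa y)^{-p}$ uniformly in $\theta$.

Statement D with $A=2A_n$, together with (4), gives the following implication for large $R$.

$(*)$ If $|t|\le R^{1/20}$ and $\mathbb P(Z^\pm_\theta\ge t)<R^{-50}$ for arbitrarily small $\theta$, then $t+2R^{-1/20}$ is nonnegative and is an almost sure upper bound for $Z^\pm_\theta$ for every $\theta$.

Let $t^\pm$ be the least common almost sure upper bound of the $Z^\pm_\theta$. It is finite, by $(*)$ with $t=R^{1/20}$. It is nonnegative, by $(*)$ with $t>t^\pm$ and $R\to\infty$. By (10), $t^++t^->2\eta$ for some $\eta>0$.

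Fix $R$ large, with $2R^{-1/20}\le\eta$. By $(*)$ and the definition of $t^-$,
$$\mathbb P(Z_\theta^-\ge-t^++\eta)\ge R^{-50}\quad\text{for all small }\theta .$$
For large $n$, apply E with $\ell=\theta L_n$, $t=t^+A_n$ and $\omega=(2+t^+)A_n\ell^2$. Its second hypothesis holds because $Z^+_{\rho\theta}\le t^+$. Its constants do not depend on $\theta$. So for large $K$ and all small $\theta$,
$$\mathbb P\big(Z^+_{K\theta}\ge t^+-(\log K)^{-6}\big)<K^{-50}.$$
Now $(*)$ gives $t^+\le t^+-(\log K)^{-6}+2K^{-1/20}$, which is false for large $K$. Hence $\chi_p<2$.

### G. Upward fluctuations

*Let $1/4<a<\chi_p<b<2$. There are $\eta>0$, arbitrarily large $\ell$, numbers $\omega\ge c\ell^a$ and cubes $Q\subset\Lambda_\ell$ of side at least $\eta\ell$ such that*
$$\mathbb P(v_\ell\ge\eta\omega\text{ on }Q)\ge\eta,\qquad W(\ell')\le\omega\max\{(\ell'/\ell)^a,(\ell'/\ell)^b\}\ \text{ for all }\ell'. \tag{11}$$

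Take peaks $L_n$ for these fixed $a,b$, and define limits $Z_\theta^\pm$ as in F. Suppose that $Z_\theta^+\le0$ almost surely for every $\theta$. Then (10) holds with the lower sign for large $n$. Apply E with $t=0$, $\ell=L_n/K_1$ and $\omega=W(L_n)$. With probability at least $1/2$ we get
$$V_{K\ell}\ge\kappa K^2(\log K)^{-6}\omega .$$
For large $K$ this contradicts $W(K\ell)\le K^b\omega$.

So $\mathbb P(Z^+_\theta>0)>0$ for some $\theta$. Put $\ell=\theta L_n$, and let $\omega$ be a large constant multiple of $W(L_n)$. The second part of (11) follows from (6). With probability bounded below, $v_\ell\ge c\omega$ at some point of the inner half. By (7), half of this bound persists on one of a bounded number of macroscopic cubes. We take the most likely one as $Q$.

## V. Avalanches

**Upper bound.** Let $X$ and $X'$ be the centred values of $M$ before and after a grain is added at $x$. By (3) they have the same law, and $X+s=X'+e_L(x)$.

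For $q\ge1$, the function $g(y)=|y|^q\operatorname{sgn}y$ satisfies $g(y+s)-g(y)\ge2^{1-q}s^q$. The mean of $2^{1-q}s^q$ is therefore at most that of $g(X+e_L(x))-g(X)$. Averaging over $x$, we get for $1\le q<p$
$$\langle s^q\rangle\le CL^2\big\langle(|X|+L^2)^{q-1}\big\rangle\le CL^2\,[L^dW(L)]^{q-1}. \tag{12}$$

**A forbidden range of heights.** Take $\ell,\omega,\eta,Q$ from (11). Put $L=K\ell$ and $\lambda=C_2K^b\omega$, where first $C_2$ and then $K$ are chosen large. For a function $H$, write $\underline H=\min_{|x|\le L/4}H(x)$. We claim that, with probability at least $\pi_0>0$ independent of $\ell$,
$$\max v_L<\lambda/2,\qquad\text{and}\qquad \underline{h_L[F,0]}\notin[\lambda,2\lambda)\ \text{ for every function }F\ge0. \tag{13}$$

Fix a smooth $\Phi$ on $\mathbb R^d$ that equals $|y|^{-d}-10$ for $|y|\ge1/8$ and is at least $2$ for $|y|\le1/4$. Let $\phi(x)=\lambda\Phi(x/L)$. For large $\ell$:

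- $\phi\le-2\lambda$ for $|x|\ge L/2$;
- $\nabla^2\phi\ge\lambda/L^2$ for $L/7\le|x|\le L$;
- $|\nabla\phi|\le C\lambda/L$ and $|\nabla^2\phi|\le C\lambda/L^2$ everywhere.

We use levels $u\in[-(3+\max\Phi)\lambda,0]$ and two step sizes,
$$\epsilon=\eta\omega/2,\qquad\epsilon'=\kappa\lambda/(3\cdot64^2).$$
For large $C_2$ we have $\epsilon\le\epsilon'\le\lambda/4$. We introduce three events.

*The low event* is $\mathcal L=\{\max v_L<\lambda/2\}$. It says that some stable function lies below $\lambda/2$. It therefore depends only on the wells below $\lambda/2$.

*The typical event* $\mathcal T$ uses a bounded number of boxes $B$ of radius $L/64$, whose inner halves meet and cover $L/5\le|x|\le L/2$. It requires $v_L\ge-\lambda$ and, for all these boxes and all levels $u\in\epsilon'\mathbb Z$,
$$h_B[0,\phi+u]\ge\phi+u+2\epsilon'\quad\text{on the inner half of }B.$$
By (3), each such inequality holds if its error is at most $\epsilon'$ in modulus. The number of conditions does not depend on $K$ or $C_2$, and $W(L),W(L/64)\le K^b\omega$. We can thus fix $C_2$ so that $\mathbb P(\mathcal T),\mathbb P(\mathcal L)\ge3/4$ for all $K\ge64$.

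*The weak-layer event* $\mathcal W$ is built at scale $\ell$. Since $b<2$, we can fix $K$ so large that $|\nabla^2\phi|\le\eta\omega/\ell^2$, and that $\phi$ varies by at most $\lambda/4$ on boxes of radius $\ell$. Cover $|x|\le L/5$ by a bounded number of translates $Q'$ of $Q$, and let $B'$ be the corresponding translates of $\Lambda_\ell$.

For each $B'$, and each level $u\in\epsilon\mathbb Z$ with $\phi+u\ge\lambda/2$ on $B'$, impose this condition:

> Every function that is stable on $B'$ at force $0$, has boundary values $\phi+u$, and is at least $\phi+u$ on $B'$, is at least $\phi+u+\epsilon$ on $Q'$.

The condition involves only wells at heights at least $\lambda/2$, and it is preserved when wells are removed. It is implied by $h_{B'}[0,\phi+u]\ge\phi+u+\epsilon$ on $Q'$. By (3) and (11), this has probability at least $\eta$.

Let $\mathcal W$ be the intersection of these conditions. Their number is bounded independently of $\ell$, so the Harris inequality gives $\mathbb P(\mathcal W)\ge2\pi_0$ for some $\pi_0>0$. The event $\mathcal W$ is positively correlated with $\mathcal T$ and independent of $\mathcal L$. Hence
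$$\mathbb P(\mathcal W\cap\mathcal T\cap\mathcal L)\ge\mathbb P(\mathcal W)\,\big[\mathbb P(\mathcal T)-\mathbb P(\mathcal L^c)\big]\ge\pi_0 .$$

On this event, let $H=h_L[F,0]$ with $F\ge0$ and $\underline H\ge\lambda$. Then $H$ is stable at force $0$, and $H\ge v_L\ge-\lambda$. So $H\ge\phi+u$ at the lowest level in $\epsilon\mathbb Z$ above $-(2+\max\Phi)\lambda$.

Suppose $H\ge\phi+u$ for this or a higher $u\in\epsilon\mathbb Z$, with $u\le-\epsilon$. We check that $H(x)\ge\phi(x)+u+\epsilon$ at every site.

1. If $|x|\ge L/2$, the right side is at most $-2\lambda$.
2. If $L/5\le|x|\le L/2$, round $u$ down to $\epsilon'\mathbb Z$, and use $\mathcal T$ and comparison.
3. If $|x|\le L/5$ and the right side is at most $\lambda$, use $\underline H\ge\lambda$.
4. If $|x|\le L/5$ and the right side exceeds $\lambda$, choose $Q'\ni x$. Then $\phi+u\ge\lambda/2$ on $B'$, and $\mathcal W$ applies to $H$.

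By induction $H\ge\phi$, so $\underline H\ge2\lambda$. This proves (13).

**Lower bound.** Since $\chi_p<2$, we have $\omega/L^2\to0$. Choose $f\asymp\omega/L^2$, with $1/f$ an integer and with a large constant of proportionality. Starting from $F=0$, add mass $f$ to each site in turn. This gives an increasing sequence of interfaces from $v_L$ to $h_L[f,0]$.

The size $L$ is $K^b\omega$-regular. By (3), and by (7) with $\omega$ enlarged by a constant, the following hold except with probability $\pi_0/2$:

- the last interface has $\underline H\ge\lambda$;
- all the interfaces are bounded in modulus by $C\omega$;
- all the interfaces satisfy (7).

If (13) also holds, a single addition takes $\underline H$ from below $\lambda$ to at least $2\lambda$. Some site with $|x|\le L/4$ then advances by at least $\lambda$. By (7), a ball of radius $cL$ advances by at least $\lambda/2$.

Let $s_x(f)$ be the steady-state response of $M$ to mass $f$ added at $x$. We have shown that
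$$\sum_x\langle s_x(f)^q\rangle\ge c\,(L^d\omega)^q .$$
A unit grain is equivalent to $1/f$ successive additions of mass $f$, and each response has the law of $s_x(f)$. For $q\ge1$, the $q$th power of their sum is at least the sum of their $q$th powers. Therefore
$$\langle s^q\rangle\ge\frac{c\,(L^d\omega)^q}{f\,|\Lambda_L|}\ge c\,L^2(L^d\omega)^{q-1}. \tag{14}$$

**The exponents.** Compare (14) with the first inequality of (12) at $q=3$. Since $\omega\to\infty$, we get $\operatorname{Var}M\ge cL^{2d}\omega^2$. On the other hand,
$$\sqrt{\operatorname{Var}M}/|\Lambda_L|\le w(L)\le CW(L)\le C\omega .$$
So along our sequence
$$L^{-d}\sqrt{\operatorname{Var}M}\asymp w(L)\asymp W(L)\asymp\omega\ge cL^a. \tag{15}$$

The exponent $a<\chi_p$ was arbitrary, and $w\le CW$ at all sizes. Hence $\chi_p=\chi$ for every large $p$, and the bounds on $\chi$ follow from (5) and Sec. IV F. Taking $p>q_0$, Eqs. (12), (14) and (15) give (2) and the formula for $\sigma(q)$.

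Equation (2) also determines how often the largest avalanches occur. Let $S=L^dw(L)$. For small $c$, at least half of $\langle s^2\rangle$ comes from $s\ge cS$. Hölder's inequality with the third moment, and Markov's inequality, then give
$$\mathbb P(s\ge cS)\asymp L^2/S$$
along the same sequence. This is the weight that $\tau=2-2/D$ predicts at the cutoff.

## VI. Various ensembles

**Slow drive.** In the steady state $z$ has the law of $\zeta_c+\nabla^2v_L$. Summation by parts gives
$$\zeta_L-\zeta_c=-\sum_xv_L(x)\Big/\sum_xe_L(x).$$
Its root mean square is at most $CW(L)/L^2$ at every size. By (15) it is at least $cL^{a-2}$ at infinitely many sizes, for each $a<\chi$. Hence $\nu=1/(2-\chi)$.

**Fixed density.** By the no-passing rule, the final interface is the least nonnegative stable function on $\mathbb Z^d$, if one exists. At density $\zeta$ it dominates $h_L[\zeta-\zeta_c,0]$ for every $L$. For $\zeta>\zeta_c$ the latter diverges in probability at the origin, because $\chi<2$. So the pile does not stabilize.

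For the lower bound on $m$, take $\ell$ from (11) and $\Delta=\eta\omega/\ell^2$. With probability at least $\eta$, we have $h_\ell[-\Delta,0]\ge\eta\omega/2$ on $Q$. Translation invariance and $\omega\ge c\ell^a$ give
$$m(\Delta)\ge c\,\omega\ge c\,\Delta^{-a/(2-a)}$$
along a sequence $\Delta\to0$.

For the upper bound, fix $b\in(\chi,2)$. Let $\ell\ge32$ satisfy $\Delta\ell^2\ge\ell^b$, and put
$$\phi(x)=\Delta\ell^2+\Delta|x|^2/(4d).$$
Let $\ell_x$ be the least power of two that is at least $\max(\ell,|x|^{1/2})$, and let $B_x=x+\Lambda_{\ell_x}$. Then $\nabla^2\phi=\Delta/2$, and $\phi\ge\Delta\ell_x^2$ on $B_x$.

Suppose the error of the test $(B_x,-\Delta,\phi)$ is at most $\kappa\Delta\ell_x^2/2$ in modulus. By (3), its solution is then nonnegative, and it is at most $\phi(x)$ at $x$. Since $\chi_p=\chi<b$ for all large $p$, we can choose $p$ so that this condition fails with probability at most $C\ell_x^{-2d-3}$. The sum over $x$ is at most $C\ell^{-3}$.

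If no test fails, gluing produces a stable function on $\mathbb Z^d$ between $0$ and $\phi$. Thus
$$\mathbb P\big(H(0)>\Delta\ell^2\big)\le C\ell^{-3}.$$
So the pile stabilizes. Summing over $\ell$ gives $m(\Delta)\le C\Delta^{-b/(2-b)}$ for small $\Delta$.

Letting $a$ and $b$ tend to $\chi$, we obtain $\gamma=1+\chi/(2-\chi)=2\nu$. This completes the proof of the theorem.

## VII. Conclusions

For this sandpile in two and three dimensions, one exponent controls the interface width, the avalanche moments, the bulk density fluctuations and the fixed-density response. The slope of $\sigma(q)$ is $D=d+\chi$, and
$$2+d=D+1/\nu,\qquad\gamma=1+\chi\nu=2\nu .$$
These relations, obtained in [3,5] from scaling assumptions, thus follow from the dynamics.

We have not computed $\chi$, shown that the upper limits are limits, or determined the size distribution below the cutoff. The relation for the mean avalanche area proposed in [5] is also not proved here. The argument uses exact tilt symmetry and the independence of the disorder at different heights. It therefore does not cover the BTW model or piles with integer transfers.
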